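\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\on}{\mathrm{on}}
\newcommand{\off}{\mathrm{off}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Def]{Remark}

\title{Smooth diffeomorphisms with few periodic points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every diffeomorphism $h$ of a closed simply connected manifold $X$, we show that $h\times\id$ on $X\times S^{24}$ is isotopic to a $C^\infty$ diffeomorphism with a bounded number of periodic orbits of each period. The proof is a Wecken construction for all periods at once.

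It follows that Shub's growth rate conjecture is false for $C^\infty$ diffeomorphisms. On $S^3\times S^3\times S^{24}$ there is one whose Lefschetz numbers grow exponentially, although its $n$th iterate has $O(n\log n)$ fixed points.
\end{abstract}
\maketitle

\section{Introduction}

The Lefschetz number $\cL(f^n)$ counts the fixed points of an iterate $f^n$ with multiplicities. If $f$ is only continuous, finitely many points can carry this count for all $n$, however large it becomes. Shub and Sullivan~\cite{SS1} showed that this cannot happen for a $C^1$ map of a closed manifold: unbounded Lefschetz numbers force infinitely many periodic points. They asked whether one always has
\begin{equation}\label{growth}
\limsup_{n\to\infty}\frac1n\log\#\Fix(f^n)\ \ge\ \limsup_{n\to\infty}\frac1n\log|\cL(f^n)|.
\end{equation}
This inequality is known as Shub's growth rate conjecture, see also~\cite{Sh}.

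We show that it fails even for $C^\infty$ diffeomorphisms, and that the failure is a general phenomenon. Let $h$ be any diffeomorphism of a closed simply connected manifold $X$, and let $m\ge12$. Then $h\times\id$ on $X\times S^{2m}$ is isotopic to a $C^\infty$ diffeomorphism $f$ with at most $C$ periodic orbits of each period, for some constant $C$ (Theorem~\ref{main}). Since $\cL(f^n)=2\cL(h^n)$, every $h$ with exponentially growing Lefschetz numbers gives a counterexample (Theorem~\ref{counter}).

One ingredient, the coalescing of orbits, is shared with Weber's equivariant Nielsen theory for discrete groups~\cite{We}. She attains the least number of fixed point orbits by moving orbits along paths into singular strata, where orbits of several classes can coalesce~\cite[Lemma~4.4, Theorem~4.5]{We}. We merge orbits of the $\Z$-action generated by $f$. The objects we move are isolated invariant sets, and the analogue of the singular stratum is a place where the dynamics has neutral directions. That action is not proper, so her theorems do not apply, and we do not use them.

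The closest earlier result is due to Graff and Jezierski~\cite{GJ}. On a simply connected manifold of dimension at least three, they find in every homotopy class a $C^1$ map with few periodic points up to any given period. Their map depends on that period, so it does not contradict \eqref{growth}. In the other direction, Babenko and Bogatyi~\cite{BB} proved that unbounded Lefschetz numbers force at least linear growth of the number of periodic orbits. Our examples attain this order.

Inequality \eqref{growth} has been proved under geometric hypotheses, for example for maps of surfaces that preserve a singular foliation~\cite{PS,HMS}. See~\cite{Xa} for a survey. Shub's entropy conjecture is a different statement. A noninvertible $C^1$ counterexample to it was announced in~\cite{OA}, but it is true for $C^\infty$ maps by Yomdin's theorem~\cite{Yo}.

Several tools come from elsewhere. Continuation and attractor--repeller pairs are Conley's~\cite{Co}. Our horseshoes are those of the anti-integrable limit~\cite{AA}, and automorphisms of shifts appear as monodromies of horseshoes in~\cite{BDK}. The commutator argument in Lemma~\ref{compute} is that of Ben-Or and Cleve~\cite{BC}; compare~\cite{Sa}. The doubling of periodic orbits in Lemma~\ref{symbolic} is a form of Boyle's blowing-up lemma~\cite{Boy}.

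The plan is the following. Section~\ref{sec2} defines continuation trees. In Section~\ref{sec3} we turn such a tree into a single diffeomorphism whose periodic orbits are those in the limit set of the tree.

Section~\ref{sec4} gives a finite list of deformations of a horseshoe which suffice to carry out any sliding block code. In Section~\ref{sec5} we move the basic sets of a Smale diffeomorphism into this horseshoe. This is where simple connectivity enters.

In Section~\ref{sec6} we build a tree with few periodic orbits in its limit set and deduce the main theorems.

\section{Continuation trees}\label{sec2}

All manifolds and maps are $C^\infty$. Orbits are two-sided, \emph{period} means least period, and SFT stands for two-sided subshift of finite type. Two diffeomorphisms are \emph{compactly isotopic} if they are joined by an isotopy that is stationary outside a compact set.

We often use the following fact. If $L$ is a hyperbolic linear automorphism and $(r_i)_{i\in\Z}$ is bounded, then
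\begin{equation}\label{lin}
v_{i+1}=Lv_i+r_i
\end{equation}
has exactly one bounded solution, and $\sup|v_i|\le\mathrm{const}(L)\sup|r_i|$.

\begin{Def}
A compact invariant set $S$ of a diffeomorphism is \emph{isolated} if it has a neighbourhood $U$ such that every orbit contained in $U$ lies in $S$.

Let $\psi_t$, $t\in I$, be a smooth path of diffeomorphisms of $W$. A \emph{continuation} is a family of sets $S(t)$ such that, for each compact interval $J\subset I$, the set $\bigcup_{t\in J}S(t)\times\{t\}$ is an isolated invariant set of the map $(p,t)\mapsto(\psi_t(p),t)$ on $W\times J$.
\end{Def}

Continuations can be reparametrized and concatenated. Most of ours come from the next lemma.

\begin{Lem}\label{cont}
\begin{enumerate}
\item If all $\psi_t$ agree near an isolated invariant set $S$, then $S(t)=S$ is a continuation.
\item Let the $\psi_t$ act on $W\times\R^k$ and cover one diffeomorphism of $W$, which has an isolated invariant set $S$. Let $S(t)$ be the union of the bounded $\psi_t$-orbits over $S$. If all $S(t)$ lie in one compact set, they form a continuation.
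\end{enumerate}
\end{Lem}

\begin{proof}
Part (1) is clear. In (2), a limit of uniformly bounded orbits over $S$ is again such an orbit, which gives compactness. An orbit in a small bounded neighbourhood is bounded and projects into $S$, which gives isolation.
\end{proof}

\begin{Def}
Let $S$ be an isolated invariant set of $\psi$. An open set $V$ \emph{splits} $S$ if $p\in S$ and $\psi(p)\in\overline V$ imply $p\in V$. We then write $S^-$ for the union of the orbits of $S$ contained in $V$, and $S^+$ for the union of those that miss $V$.
\end{Def}

The sets $S^-$ and $S^+$ are isolated invariant sets, possibly empty, and $S^+$ misses $\overline V$. Every other orbit of $S$ meets both $V$ and the complement of $\overline V$.

\begin{Def}
Let $(\psi_\lambda)_{\lambda\in\R^l}$ be a smooth family of diffeomorphisms of $W$. A \emph{branch} is a smooth path $\lambda(t)$, defined on an interval $[a,a_1]\subset[0,1)$ with $a<a_1$ or on an interval $[a,1)$, together with a continuation $S(t)$ for $\psi_{\lambda(t)}$. Both must be constant near the endpoints that belong to the interval. We call $t$ the \emph{level}.

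A \emph{continuation tree} is a rooted tree of branches with these properties.
\begin{itemize}
\item The root starts at level $0$, and a branch over $[a,1)$ has no children.
\item A branch over $[a,a_1]$ has two children. They start at level $a_1$ with the parameter $\lambda(a_1)$ and with the two sets of a splitting of $S(a_1)$.
\item Only finitely many branches start below any level $t<1$.
\item All the sets $S(t)\times\{\lambda(t)\}$ lie in one compact subset of $W\times\R^l$.
\end{itemize}
The \emph{limit set} $\Omega$ consists of all limits of points of $S(t_\nu)\times\{\lambda(t_\nu)\}$, taken on arbitrary branches, with $t_\nu\to1$.
\end{Def}

The limit set is compact and invariant under $\Psi(p,\lambda)=(\psi_\lambda(p),\lambda)$. Different branches may run through the same points, and this is how orbits will coalesce.

\section{The Coalescing Property}\label{sec3}

In this section $X$ is a closed manifold, $W=X\times\R^k$, and $\psi_0=h\times L$ with $L$ linear and hyperbolic. We fix a continuation tree whose root starts with $\lambda=0$ and $S=X\times\{0\}$.

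We first make the parameter a dynamical variable, which gives a single isotopy. Put $Z=W\times\R^{l+1}$, with points $z=(p,b)$ and $b=(\lambda,w)$.

\begin{Lem}\label{lift}
There are a smooth family $(\Phi_t)_{t\in\R}$ of diffeomorphisms of $Z$ and a closed set $\cA\subset Z\times[0,1)$, invariant under $\Phi(z,t)=(\Phi_t(z),t)$, with the following properties.
\begin{enumerate}
\item For $t\le0$ we have $\Phi_t=h\times L\times c\id$, where $0<c<1$. The family does not depend on $t$ for $t\ge1$, nor outside a compact subset of $Z$.
\item The set $\cA$ meets level $0$ in $X\times\{0\}$. Its closure in $Z\times[0,1]$ is compact and meets level $1$ in $\Omega\times\{0\}$, where $\Phi_1$ acts as $\Psi$.
\item There are pairs $(a,\widehat V)$, called \emph{gates}, with $0<a<1$ and $\widehat V$ open in $Z\times[a,1)$, only finitely many of which have $a$ below any level $t<1$. There is a bounded closed neighbourhood $\cN$ of $\cA$ in $Z\times[0,1)$ such that:
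\begin{enumerate}
\item for every gate, if $x\in\cN\setminus\widehat V$ has level at least $a$, then $\Phi(x)$ is not in the closure of $\widehat V$;
\item every orbit in $\cN$ lies in $\cA$, or for some gate has level greater than $a$ and meets both $\widehat V$ and the complement of its closure.
\end{enumerate}
\end{enumerate}
\end{Lem}

\begin{proof}
1) We pull the branches apart. Assign the interval $(-1,1)$ to the root, and assign to the children of a branch the two open halves of its interval. On each branch we choose a smooth function $\omega(t)$, with $\omega=0$ on the root. For two children starting at level $a$, choose $a'>a$ such that both are constant on $[a,a']$ and extend beyond $a'$. On $[a,a']$ let $\omega$ be the midpoint of the parent's interval. After $a'$ let $\omega$ lie in the child's own interval and equal its midpoint near the end of the branch.

The \emph{position} of a branch is $b(t)=(\lambda(t),(1-t)\omega(t))$. Its \emph{lift} is the union of the sets $S(t)\times\{b(t)\}\times\{t\}$. Different lifts are disjoint, except that the lifts of two children start inside the last slice of the lift of their parent. Let $\cA$ be the union of all lifts.

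2) Near a splitting level, the positions of the parent and the children are given by the same formula. So there is a smooth map $v\colon Z\times[0,1)\to\R^{l+1}$ which equals $b(t)-b$ near the lift of each branch. We can arrange $v=-b$ for small $t$, and for $z$ outside a fixed compact set.

Choose a smooth $\varepsilon\colon[0,1)\to(0,1)$, constant near $0$, such that $b\mapsto b+\varepsilon(t)v(p,b,t)$ is always a diffeomorphism and such that $\varepsilon$ and $\varepsilon v$ extend smoothly by zero to $t\ge1$. One can take $\varepsilon=\sum\varepsilon_i\alpha_i$, where $(\alpha_i)$ is a partition of unity on $[0,1)$ and the $\varepsilon_i$ decrease fast enough. Let $\kappa(t)$ be smooth, equal to $0$ near $t=0$, and equal to $1$ from a level on which lies in the initial constant part of the root. Put
\[
\Phi_t(p,b)=\bigl(\psi_{\kappa(t)\lambda'}(p),\,b'\bigr),\qquad b'=(\lambda',w')=b+\varepsilon(t)v(p,b,t).
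\]
This is a composite of two fibrewise diffeomorphisms. Extend it as a constant family to $t\le0$. Finally, cut off the vector field that generates $\Phi_t$ outside a large compact set, so that nothing changes near the closure of $\cA$. Then (1) and (2) hold, with $c=1-\varepsilon(0)$.

3) We define one gate for each splitting. Let it occur at level $a$, with open set $V\subset W$, and let $b(t)$ be the common position of the children on $[a,a']$. Put
\[
V_1=\{(p,b,t)\mid p\in V,\ |b-b(t)|<\eta,\ a\le t<a'\}.
\]
Here $\eta$ is so small that $\overline{V_1}$ meets only the lifts of the parent and the two children. Let $\mathcal D$ be the union of the lifts of the child starting with $S^-$ and of all its descendants. Above level $a$, the set $\mathcal D$ is open and closed in $\cA$. Choose an open set $V_2$ which contains the part of $\mathcal D$ at levels $\ge(a+a')/2$, whose levels are bounded away from $a$ from above, and whose closure meets $\cA$ only in $\mathcal D$. Put $\widehat V=V_1\cup V_2$.

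Property (a) holds for $x\in\cA$. At level $a$ this is the definition of a splitting. Above level $a$ it holds because both $\widehat V$ and its closure meet $\cA$ exactly in the invariant set $\mathcal D$. The points violating (a) form a closed set, since the family of gates is locally finite. So (a) holds in a neighbourhood of $\cA$.

It suffices to prove (b) near each level $\tau$. The slice of $\cA$ at $\tau$ is a finite disjoint union of compact invariant sets $S(\tau)\times\{b(\tau)\}$, where at a splitting we count the parent. An orbit of level $t$ in a small neighbourhood of this slice stays near one of these sets. There $b-b(t)$ is multiplied by $1-\varepsilon(t)$ at each step. The orbit is bounded in the past, so $b=b(t)$ along it.

Hence its $W$-component is a $\psi_{\lambda(t)}$-orbit near $S(\tau)$. It lies in $S(t)$, unless the branch splits at $\tau$ and $t>\tau$. In that case $\lambda(t)=\lambda(\tau)$ and the orbit lies in $S(\tau)$. Then it lies in $S^+$ or $S^-$, or it meets both $V$ and the complement of $\overline V$. This proves (b).
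\end{proof}

By \eqref{lin} there is a compact set $Q\subset Z$ which contains every periodic sequence satisfying $z_{i+1}=\Phi_{t_i}(z_i)$, whatever the $t_i$ are. We enlarge $\cA$ by $X\times\{0\}\times[-1,0]$ and $\cN$ by $Q\times[-1,0]$. Property (3b) still holds, because the bounded orbits of $\Phi_0$ lie in $X\times\{0\}$.

Let $\delta$ be a positive continuous function on $[-1,1)$. A \emph{$\delta$-chain} is a sequence $(z_i,t_i)_{i\in\Z}$ in $\cN$ with $z_{i+1}=\Phi_{t_i}(z_i)$ and $|t_{i+1}-t_i|\le\delta(t_i)$.

\begin{Lem}\label{chains}
Let $\cK\subset\cN$ be closed and disjoint from $\cA$. Then there is a $\delta$ such that no periodic $\delta$-chain has a point of lowest level in $\cK$.
\end{Lem}

\begin{proof}
By (3a), compactness and local finiteness, there is a function $\delta_0(t)\le(1-t)/10$ with the following property. For every gate, no $\delta_0$-chain steps into $\widehat V$ from a point outside $\widehat V$ of level at least $a$.

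For $j\ge0$ let $J_j=[1-2^{1-j},1-2^{-j}]$, and let $J_j'$ be the union of $J_j$ and its neighbours. We claim that some $\eta_j>0$ has this property: if the steps of a periodic $\delta_0$-chain that start in $J_j'$ change the level by at most $\eta_j$, then the chain has no lowest point in $\cK$ with level in $J_j$.

Otherwise take counterexamples with $\eta_j\to0$, indexed so that the lowest point has index $0$. A step that ends near $J_j$ starts in $J_j'$. So a subsequence converges termwise to a $\Phi$-orbit in $\cN$ through a point of $\cK$. This orbit is not in $\cA$. By (3b) it has level greater than $a$, and meets both $\widehat V$ and the complement of its closure, for some gate. The approximating chains then lie entirely above level $a$ and meet both $\widehat V$ and its complement. Being periodic, they step into $\widehat V$, a contradiction.

Any $\delta\le\delta_0$ with $\delta\le\eta_j$ on $J_j'$ for all $j$ has the required property.
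\end{proof}

We now make the level a dynamical variable as well.

\begin{Thm}\label{coalesce}
Let $L'=L\times c\id\times\left(\begin{smallmatrix}1&1\\1&2\end{smallmatrix}\right)$, acting on $\R^{k+l+3}$. There is a diffeomorphism of $X\times\R^{k+l+3}$, compactly isotopic to $h\times L'$, whose periodic orbits correspond bijectively, with equal periods, to the periodic orbits of $\Psi$ in $\Omega$.
\end{Thm}

\begin{proof}
1) We make three choices, in this order. Let $E\colon Z\times\R\to[0,1]$ be a smooth function whose zero set is $\overline{\cA}\cup(Z\times(-\infty,-1])$.

Let $\rho\colon\R\to\R$ be smooth and nonincreasing. We require that $\rho>0$ for $t<1$, that $\rho<0$ for $t>1$, that $\rho(-1)\le\frac12$, and that $\rho(t)=-t$ for large $|t|$. Put $r=\sqrt{2\rho}$ on $[-1,1]$. We choose $\rho$ so small on $[0,1)$ that
\begin{equation}\label{big}
E(z,t)>3r(t)\qquad\text{for }(z,t)\in(Q\times[0,1))\setminus\cN .
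\end{equation}

Apply Lemma~\ref{chains} to $\cK=\{(z,t)\in\cN\mid E(z,t)\ge\rho(t)\}$. Choose a smooth $\delta_1\colon\R\to[0,1]$ which vanishes only at $t=1$, equals $1$ for large $|t|$, and satisfies $|\delta_1'|<\frac12$ and $\delta_1\le\delta$ on $[-1,1)$. Let $\beta\colon\R\to[0,1]$ equal $1$ on $[-1,1]$ and have support in $[-2,2]$. Put
\[
\Delta(s,t)=\beta(s)\delta_1(t)+1-\beta(s),\qquad q(s)=\frac{s^2}{1+s^2}.
\]
Define $G(z,s,t)=(z',s',t')$ on $Z\times\R^2$ by
\[
s'=s+q(s)-\rho(t)+E(z,t),\qquad z'=\Phi_t(z),\qquad t'=t+\Delta(s',t)\,s'.
\]
Since $|q'|<1$ and $|s\,\partial_t\Delta|<1$, this is a composite of three fibrewise diffeomorphisms.

2) Let $(z_i,s_i,t_i)$ be a periodic orbit of $G$. Then $z_i\in Q$. We claim that
\begin{equation}\label{finger}
q(s_i)\le\rho(t_i)\quad\text{for all }i.
\end{equation}
If $s\ge0$ and $q(s)>\rho(t)$, then $s'>s$ and $t'\ge t$. So this region is forward invariant, and $s$ increases strictly in it.

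If $s'<0$ and $q(s')>\rho(t')$, then $t\ge t'$ and hence $\rho(t)<q(s')$. The function $s+q(s)$ is increasing, so $s\ge s'$ would give $s'\ge s'+q(s')-\rho(t)>s'$. Therefore $s<s'$ and $q(s)>\rho(t)$. So this second region is backward invariant, and $s$ increases strictly in it. Neither region contains a periodic point, which proves \eqref{finger}.

3) In particular $t_i\le1$. If $t_i=1$ for some $i$, then $s_i=0$ and so $t_{i-1}=1$. Thus $t_i=1$ and $s_i=0$ for all $i$, and $E(z_i,1)=0$. Hence $(z_i)$ is a periodic orbit in $\Omega\times\{0\}$. Conversely, each such orbit gives a periodic orbit of $G$.

4) Suppose now that all $t_i<1$, and let $t_j$ be the smallest. Then $s_j\le0\le s_{j+1}$. Since $s_j+q(s_j)\le0$, we get
\begin{equation}\label{kick}
E(z_j,t_j)\ge\rho(t_j)>0 .
\end{equation}
So all $t_i$ lie in $(-1,1)$, and \eqref{finger} gives $|s_i|\le r(t_i)\le1$. Hence $|t_{i+1}-t_i|\le\delta(t_i)$.

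We also have $s_{i+1}\le r(t_i)$, because $s_{i+1}>0$ implies $t_{i+1}\ge t_i$. It follows that
\[
E(z_i,t_i)=s_{i+1}-s_i-q(s_i)+\rho(t_i)\le3r(t_i).
\]
By \eqref{big}, the points $(z_i,t_i)$ form a periodic $\delta$-chain in $\cN$. By \eqref{kick}, it has a lowest point in $\cK$. This contradicts the choice of $\delta$, so this case does not occur.

5) It remains to make the support compact. The map $h\times L'$ is given by $s'=s+t$, $z'=\Phi_0(z)$, $t'=t+s'$. Deform these three formulas, in this order, into those for $G$. Use linear interpolation for $s'$ and $t'$, and the isotopy $\Phi$ for $z'$. The resulting isotopy from $h\times L'$ to $G$ is generated by a vector field with bounded Euclidean component.

Multiply this field by a compactly supported function with values in $[0,1]$. The Euclidean component of the new map differs from $L'$ by a bound that does not depend on the function. By \eqref{lin}, the periodic orbits of the new map and of $G$ lie in one fixed compact set. If the function equals $1$ on a large enough set, the two maps agree on that compact set.
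\end{proof}

\section{Symbolic Moves}\label{sec4}

A continuation tree may have infinitely many branches, but they must all stay in one finite-dimensional family. In this section we construct a family in which arbitrary recodings of a subshift can be performed.

Fix $N\ge3$. Identify $F=\Z/N$ with $\{0,\dots,N-1\}\subset\R$, and put $K=10N$. We work on $\R^{16}$, a product of eight planes. Seven of them are called \emph{tracks} and are named $M,M',C,U,A,B,T$. The eighth is called the \emph{switch}. On a track and on the switch, our maps have the form
\[
(y,\bar y)\mapsto\bigl(K(y-R)-\bar y,\ y\bigr),\qquad (u,\bar u)\mapsto\bigl(\Gamma-\bar u/100,\ u\bigr).
\]
The \emph{rule} $R$ of the track is a smooth function independent of $\bar y$, and $\Gamma$ is a smooth function of the unbarred coordinates. We write $\psi^{\rm lin}$ for the hyperbolic linear map in which all rules and $\Gamma$ are zero.

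Along an orbit, a track satisfies
\begin{equation}\label{track}
y_{i+1}+y_{i-1}=K(y_i-R_i).
\end{equation}
For given $R_i\in[0,N-1]$ there is exactly one bounded solution, and it satisfies $|y_i-R_i|\le2(N-1)/(K-2)<\frac15$.

Fix a smooth function $\chi$ which equals $a$ on $[a-\frac13,a+\frac13]$ for each $a\in F$. A track is \emph{free} if its rule is $\chi(y)$. By \eqref{track}, the orbits of a free track that stay within $\frac13$ of $F$ form a copy of the full shift $F^\Z$. So every SFT in $F^\Z$ becomes an isolated invariant set. The symbols $a_{-1}$, $a_0$, $a_1$ are the integers nearest to $\bar y$, $y$ and $K(y-\chi(y))-\bar y$.

Fix an odd smooth function $\varphi\colon\R\to[-1,1]$ with $\varphi'(0)=3$ and $\varphi(u)\ge\min(2u,1)$ for $u\ge0$. Put $\Gamma_0=1$, $\Gamma_1=\varphi$ and $\Gamma_2=-\varphi$. On signs, these act as ``reset'', ``keep'' and ``flip''.

\begin{Lem}\label{switch}
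Let $c\in\{0,1,2\}^\Z$, and consider bounded solutions of $u_{i+1}=\Gamma_{c_i}(u_i)-u_{i-1}/100$.
\begin{enumerate}
\item If $|u_{i+1}|\le\frac34$, then $|u_i|<\frac12$ and $c_i\ne0$.
\item If $|u_i|<\frac34$ for all $i$, then $u=0$.
\item The solutions with $|u_i|\ge\frac34$ for all $i$ correspond bijectively to the sequences $e\in\{\pm1\}^\Z$ with $e_{i+1}=\Gamma_{c_i}(e_i)$. They satisfy $|u_i-e_i|\le\frac1{99}$.
\end{enumerate}
\end{Lem}

\begin{proof}
We have $\sup|u_i|\le\frac{100}{99}$. If $|u_i|\ge\frac12$ or $c_i=0$, then $u_{i+1}$ is within $\frac1{99}$ of $\pm1$. This gives (1). In case (2), the number $\mu=\sup|u_i|$ satisfies $\mu\ge2\mu-\mu/100$ by (1), so $\mu=0$. In case (3) the equation reads $u_{i+1}+u_{i-1}/100=e_{i+1}$, where $e_i$ is the sign of $u_i$. For each $e$ this equation has one bounded solution.
\end{proof}

Let $\psi^\off$ be the map with all tracks free and $\Gamma=0$. Let $\psi^\on$ be the map with all tracks free and $\Gamma=\Gamma^\on$. Here $\Gamma^\on$ is a fixed bounded function of $y_C$ and $u$ which equals $\Gamma_c(u)$ when $|y_C-c|\le\frac13$ and $c\in\{0,1,2\}$.

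\begin{Def}
A \emph{state} is an SFT $\Sigma$ whose sequences have one $F$-valued component for each track and a further component $e\in\{-1,0,1\}^\Z$. It is of one of two kinds.
\begin{itemize}
\item The switch is \emph{off}, and $e=0$.
\item The switch is \emph{on}, the track $C$ takes values in $\{0,1,2\}$, and $e_{i+1}=\Gamma_{C_i}(e_i)$. Moreover, either $e=0$ throughout $\Sigma$, or $e$ takes the values $\pm1$ throughout $\Sigma$.
\end{itemize}
Its \emph{realization} $|\Sigma|\subset\R^{16}$ is given by the bounded solutions of \eqref{track}, with the symbols as the $R_i$, and of $u_{i+1}+u_{i-1}/100=e_{i+1}$.
\end{Def}

By Lemma~\ref{switch}, $|\Sigma|$ is an isolated invariant set of $\psi^\off$ or $\psi^\on$, and it is conjugate to $\Sigma$.

A \emph{local rule} for a track $k$ is an $F$-valued function of $e_0$ and of the symbols at the places $-1,0,1$ on the other tracks. There are finitely many local rules. For each of them fix a smooth representative on $\R^{16}$ with values in $[0,N-1]$. We take it independent of track $k$ and of $\bar u$, and locally constant near all realizations.

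\begin{Lem}\label{overwrite}
Let $\Sigma$ be a state and $k$ a track, with $k\ne C$ if the switch is on. Let $R$ and $R'$ be local rules for $k$, and suppose that track $k$ is given by $R$ on $\Sigma$. Then $|\Sigma|$ continues to the realization of the state in which track $k$ is given by $R'$ instead. The other tracks stay free and unchanged.
\end{Lem}

\begin{proof}
Change the rule of track $k$ linearly from $\chi(y)$ to $R$, then to $R'$, then back to $\chi(y)$. On the first and the last segment the map does not change near the invariant set, so Lemma~\ref{cont}(1) applies.

On the middle segment, the other seven planes evolve independently of track $k$. Forgetting track $k$ is a conjugacy from $\Sigma$ onto an SFT, so the projection of $|\Sigma|$ to these planes is isolated. Now apply Lemma~\ref{cont}(2) and \eqref{track}.
\end{proof}

We call $M,M',C,U$ the \emph{data tracks}.

\begin{Lem}\label{compute}
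Let $\Sigma$ be a state with $B\equiv1$ and $T\equiv0$. Let $k$ be a data track, with $k\ne C$ if the switch is on. Let $R$ be any $F$-valued sliding block code of $e$ and the other data tracks. Then finitely many applications of Lemma~\ref{overwrite} add $R$ to track $k$. The other data tracks stay free and unchanged throughout, and $A$, $B$, $T$ are restored at the end.
\end{Lem}

\begin{proof}
Let $\mathcal R$ be the ring of operators on $F^\Z$ generated by the shifts $\sigma^{\pm1}$ and by the multiplications with functions of the current symbols of $e$ and the other data tracks. For $r\in\mathcal R$ and distinct $i,j\in\{k,A,B\}$, let $E_{ij}(r)$ be the operation that adds $r(\text{track }j)$ to track $i$.

If $r$ is a generator, then $E_{ij}(r)$ takes three applications of Lemma~\ref{overwrite}. First write $(\text{track }i)+r(\text{track }j)$ on $T$. Now track $i$ is a local function of $T$ and the other components, so it can be replaced by a copy of $T$. Finally $T$ is a copy of track $i$, so it can be replaced by $0$.

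For $\{i,j,l\}=\{k,A,B\}$ we have
\[
E_{ij}(r+r')=E_{ij}(r)E_{ij}(r'),\qquad E_{ij}(rr')=[E_{il}(r),E_{lj}(r')],
\]
and $E_{ij}(r)^{-1}=E_{ij}(r)^{N-1}$. So every $E_{ij}(r)$ can be performed.

The indicator function of a word is obtained from the constant sequence $1$ by alternating shifts and multiplications. Hence $R=r(1)$ for some $r\in\mathcal R$, and $E_{kB}(r)$ adds $R$ to track $k$.
\end{proof}

\begin{Lem}\label{double}
Let $\Sigma$ be a state with the switch off, with $U\equiv0$, and with $C$ taking values in $\{0,1,2\}$. Define two states with the switch on. The state $\Sigma^+$ consists of all extensions of sequences in $\Sigma$ by $e\in\{\pm1\}^\Z$ with $e_{i+1}=\Gamma_{C_i}(e_i)$. The state $\Sigma^-$ consists of the sequences in $\Sigma$ with no $0$ on track $C$, with $e=0$.
\begin{enumerate}
\item The set $|\Sigma|$ continues to a set that splits into $|\Sigma^+|$ and $|\Sigma^-|$.
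\item The set $|\Sigma^+|$ continues to the realization of a conjugate state with the switch off, in which $e$ has been moved to track $U$.
\end{enumerate}
All tracks other than $U$ stay free and unchanged.
\end{Lem}

\begin{proof}
1) Change $\Gamma$ linearly from $0$ to $\Gamma^\on$ and apply Lemma~\ref{cont}(2). By Lemma~\ref{switch}, the set $V=\{|u|<\frac34\}$ gives the splitting.

2) Use Lemma~\ref{overwrite} to write $U_i=1$ if $\Gamma_{C_i}(e_i)=1$, and $U_i=2$ otherwise. Fix a bounded function $\Gamma^U$ of $y_U$ which equals $1$ within $\frac13$ of $1$, and equals $-1$ within $\frac13$ of $2$. Near the invariant set we have $\Gamma^\on=\Gamma^U$. Change $\Gamma$ linearly to $\Gamma^U$, using Lemma~\ref{cont}(1), and then to $0$, using Lemma~\ref{cont}(2).
\end{proof}

All the maps in these lemmas belong to one family. Indeed, changing a rule or $\Gamma$ amounts to precomposing with a shear, which adds to one barred coordinate a function of the other coordinates. For each plane take the span of the finitely many functions that occur, and let $\mathcal V$ be the direct sum of these eight spaces. Composing $\psi^\off$ with the eight shears in a fixed order gives a smooth family of diffeomorphisms parametrized by $\mathcal V$.

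This family contains our maps, since in each of them at most one track is not free, its rule does not involve $\bar u$, and $\Gamma$ involves no barred coordinate. Thus \emph{all continuations in Lemmas~\ref{overwrite}--\ref{double} run along a fixed finite set of line segments in $\mathcal V$}.

\section{Standard Position of the Basic Sets}\label{sec5}

From now on $X$ is closed and simply connected, of dimension at least $2$. We use the following published results.

Every diffeomorphism of a closed manifold is isotopic to a \emph{Smale diffeomorphism}, that is, one that satisfies Axiom~A and strong transversality and has zero-dimensional nonwandering set~\cite{Sm,SS2}. Its basic sets $\Lambda_1,\dots,\Lambda_\ell$ are isolated, hyperbolic, and conjugate to SFTs~\cite{Bo}. With a suitable numbering there is a filtration by compact sets $\emptyset=X_0\subset\dots\subset X_\ell=X$ such that $h(X_i)\subset\operatorname{int}X_i$ and $\Lambda_i$ is the maximal invariant subset of $X_i\setminus X_{i-1}$~\cite{Sh2}.

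Assume that $h$ is a Smale diffeomorphism. The open sets $X\setminus X_i$ then split $X$ successively into its basic sets.

We first make the unstable bundles orientable. Put $Y=X\times\R^2$ and
\[
g_0(\xi,u,\bar u)=(h(\xi),-\bar u/100,u).
\]
We call an isolated hyperbolic set \emph{oriented} if it is conjugate to an SFT, its stable bundle has constant positive rank, and its unstable bundle has an invariant continuous orientation.

\begin{Lem}\label{orient}
For each basic set $\Lambda$ of $h$, the invariant set $\Lambda\times\{0\}$ of $g_0$ continues to a set that splits into two oriented hyperbolic sets.
\end{Lem}

\begin{proof}
Since $\Lambda$ is zero-dimensional, its unstable bundle has a continuous orientation. Let $\epsilon(\xi)=\pm1$ record whether $Dh$ preserves it at $\xi$, with $\epsilon=1$ if the rank is zero. Extend $\epsilon$ to a smooth function on $X$ that is locally constant near $\Lambda$. Consider
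\[
g_\tau(\xi,u,\bar u)=\bigl(h(\xi),\ \tau\epsilon(\xi)\varphi(u)-\bar u/100,\ u\bigr),\qquad0\le\tau\le1.
\]
By Lemmas~\ref{cont}(2) and~\ref{switch}, we reach a set that splits into $\Lambda\times\{0\}$ and the double cover of $\Lambda$ given by the sign sequences with $e_{i+1}=\epsilon(\xi_i)e_i$.

On the double cover the plane is contracted, and multiplying the chosen orientation by $e$ makes it invariant.

On $\Lambda\times\{0\}$ the derivative in the plane is $\left(\begin{smallmatrix}3\epsilon&-1/100\\1&0\end{smallmatrix}\right)$. It has determinant $1/100$. It preserves and expands the cone $|\bar u|\le|u|$, where it multiplies the sign of $u$ by $\epsilon$. So it adds a stable line and an unstable line, and the orientation character of the unstable bundle becomes $\epsilon^2=1$.
\end{proof}

\begin{Lem}\label{standard}
Let $\Lambda$ be an oriented hyperbolic set of a diffeomorphism $g$ of $Y$. There is an SFT $\Sigma_1$, on $d$ symbols, such that the following holds for every $N\ge\max(d,3)$. The invariant set $\Lambda\times\{0\}$ of $g\times\psi^{\rm lin}$ continues to the invariant set $\{\xi_0\}\times|\Sigma|$ of a product $g_*\times\psi^\off$. Here $\xi_0$ is a hyperbolic fixed point of $g_*$, and the state $\Sigma$ has $\Sigma_1$ on track $M$ and zeros elsewhere.
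\end{Lem}

\begin{proof}
1) Let $n=\dim Y\ge4$, and orient $Y$. Choose continuous frames of the unstable and stable bundles over $\Lambda$ that are orthonormal in an adapted metric and compatible with the orientations of the unstable bundle and of $Y$. In these frames $Dg$ has two blocks $D^u$ and $D^s$, with
\[
\|(D^u)^{-1}\|\le\mu,\qquad\|D^s\|\le\mu,\qquad\det D^u>0,
\]
where $\mu<1$. The sign of $\det D^s$ is constant. The invertible block matrices with these four properties form a path connected set $\mathcal H$. Fix $D\in\mathcal H$. One block has size at least $2$, and a full rotation in a plane of that block is a loop in $\mathcal H$ which generates $\pi_1(GL_n(\R),D)$.

Use the maximum of the norms of the two blocks on $\R^n$, and let $\mathbb B$ be the closed ball of radius $r$. Choose $\eta>0$ with $\mu+2\eta<1$ and with $\eta\|Dg^{-1}\|<1$ on $\Lambda$. Take $r$ small, and then a sufficiently fine Markov partition of $\Lambda$ into open and closed pieces. For each piece $a$ let $c_a\colon\R^n\to Y$ be an embedding which near $0$ is the exponential chart given by the frame at a point of $a$. Then $a\subset c_a(\mathbb B)$, and for every allowed transition $e\colon a\to b$ we have
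\[
c_b^{-1}gc_a=D_e+\rho_e\quad\text{on }\mathbb B.
\]
Here $D_e\in\mathcal H$ is a value of $Dg$, the map $\rho_e$ is $\eta$-Lipschitz, and $|\rho_e(0)|\le\eta r$. Let $\Sigma_1$ be the edge shift of the partition.

Take any sequence of maps $D_i+\tau_i\rho_{e_i}$ with $D_i\in\mathcal H$ and $\tau_i\in[0,1]$. It has exactly one orbit in $\mathbb B$. This orbit has norm at most $(\mu+2\eta)r$ and depends continuously on the data. Indeed, solving for the stable component forwards and the unstable component backwards defines a contraction on sequences in $\mathbb B$.

2) Let $R$ be a smooth function on $Y$ which near $\Lambda$ equals the current edge symbol. Change the rule of track $M$ linearly from $0$ to $R$, and then make all tracks free. By Lemma~\ref{cont}, we reach the map $g\times\psi^\off$ and the set of all pairs consisting of a point of $\Lambda$ and the realization of its itinerary.

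3) For each edge $e$, join $D_e+\rho_e$ linearly to $D_e$, and then join $D_e$ to $D$ inside $\mathcal H$. This gives a path $g_e(\tau)$ of embeddings of $\mathbb B$. By the disc theorem there are ambient isotopies moving all the $c_a$, on a large ball, to one chart $c$. Call the moving charts $c_a(\tau)$. By isotopy extension there are compactly supported isotopies $\gamma_e(\tau)$ of $g$ with
\[
\gamma_e(\tau)\circ c_a(\tau)=c_b(\tau)\circ g_e(\tau)\quad\text{on }\mathbb B .
\]
At the end, $\gamma_e\circ c=c\circ D$ on $\mathbb B$ for all $e$.

4) The map $\gamma\mapsto\gamma\circ c|_{\mathbb B}$, from the diffeomorphisms compactly isotopic to $g$ to the embeddings of $\mathbb B$, is a fibration~\cite{Pa,Ce}. The space of embeddings is weakly equivalent to the frame bundle of $Y$. Since $Y$ is simply connected, the fundamental group of the frame bundle is generated by the full rotation of step~1.

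Fix an edge $e_0$. The reverse of $\gamma_e$, followed by $\gamma_{e_0}$, projects to a loop of embeddings. If this loop is essential, extend $g_e$ by the full rotation in $\mathcal H$, and extend $\gamma_e$ accordingly. The loop is now null-homotopic. So the path from the end of $\gamma_e$ to the end $g_*$ of $\gamma_{e_0}$ is homotopic, relative to its endpoints, to a path in the fibre. Append this path to $\gamma_e$. We make these extensions during common time intervals, keeping a path stationary when it needs none.

Now all the $\gamma_e$ run from $g$ to $g_*$ and are homotopic relative to their endpoints. Hence there is a smooth family $\gamma_y$, $y\in\R$, of paths from $g$ to $g_*$, with $\gamma_y=\gamma_e$ for $|y-e|\le\frac13$. The isotopy
\[
(\xi,z)\mapsto\bigl(\gamma_{y_M}(\tau)(\xi),\ \psi^\off(z)\bigr)
\]
joins $g\times\psi^\off$ to $g_*\times\psi^\off$. Over each sequence in $\Sigma_1$ take the unique orbit in the moving balls $c_a(\tau)(\mathbb B)$ given by step~1. These orbits form a continuation, which ends with $\{c(0)\}\times|\Sigma|$.
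\end{proof}

\section{The Failure of the Growth Rate Inequality}\label{sec6}

We now remove the short periodic orbits from a subshift, one period at a time. Write $P_m$ for the number of points of period $m$. We use Krieger's embedding theorem~\cite{Kr}, \cite[Section~10.1]{LM}: a subshift $\Sigma$ embeds in a mixing SFT $\Sigma'$ if it has smaller entropy and $P_m(\Sigma)\le P_m(\Sigma')$ for all $m$.

\begin{Lem}\label{symbolic}
Let $\Sigma_1$ be an SFT on at most $d$ symbols, and let $N=12d$. There are SFTs $\Sigma_n$, sliding block codes $c_n\colon\Sigma_n\to\{0,1,2\}^\Z$, and embeddings $\iota_n\colon\Sigma_n\to F^\Z$, where $\iota_1$ is the inclusion, with these properties.
\begin{enumerate}
\item $\Sigma_{n+1}=\{(a,e)\in\Sigma_n\times\{\pm1\}^\Z\mid e_{i+1}=\Gamma_{c_n(a)_i}(e_i)\text{ for all }i\}$.
\item The sequence $c_n(a)$ contains no $0$ exactly when $a$ has period $n$. In that case it is a shift of $(2\,1^{n-1})^\infty$.
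\item For each $k$ and all sufficiently large $n$, no $k$-periodic word of length $6k+1$ occurs in $\iota_n(\Sigma_n)$.
\end{enumerate}
\end{Lem}

\begin{proof}
Given $\Sigma_n$, choose a base point on each orbit of period $n$. Put $c_n(a)_0=0$ unless $a$ agrees on $[-n,n]$ with a point of period $n$. Such a point is unique. Put $c_n(a)_0=2$ if it is a base point, and $c_n(a)_0=1$ otherwise. Then (2) holds, and (1) defines $\Sigma_{n+1}$.

The projection $\Sigma_{n+1}\to\Sigma_n$ is at most two-to-one, so all $\Sigma_n$ have entropy at most $\log d$. An orbit of period $n$ lifts to a single orbit of period $2n$. Any other periodic orbit contains a reset, and so lifts to a single orbit of the same period. By induction, $\Sigma_n$ has no periods less than $n$, and its orbits of period $m$ come from distinct orbits of $\Sigma_1$ with periods dividing $m$. Hence $P_m(\Sigma_n)\le md^m$.

Let $w_j$ be the prefix of length $j\ge1$ of the Thue--Morse sequence, which contains no cubes~\cite{Lo}. The two-sided concatenations of the words $*w_j$ and $*w_{j+1}$ form a mixing SFT on $\{0,1,*\}$. It has a point fixed by $\sigma^m$ for every $m\ge(j+1)(j+2)$. Let $\Theta_j\subset F^\Z$ be its product with the full shift on $4d$ symbols. For these $m$ we get
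\[
P_m(\Theta_j)\ge\tfrac12(4d)^m\ge md^m .
\]
By Krieger's theorem, $\Sigma_n$ embeds in $\Theta_j$ when $n\ge(j+1)(j+2)$. Let $\iota_n$ be such an embedding with $j$ as large as possible. For $2\le n<6$, use Krieger's theorem to embed $\Sigma_n$ in $F^\Z$.

If $j\ge6k$, a word of length $6k+1$ in $\Theta_j$ contains at most one $*$. So its first component contains a subword of the Thue--Morse sequence of length $3k$, and the word cannot be $k$-periodic.
\end{proof}

\begin{Prop}\label{tree}
Let $h$ be a Smale diffeomorphism of $X$ with $\ell$ basic sets. There are a smooth family $(\psi_\lambda)_{\lambda\in\R^3}$ of diffeomorphisms of $Y\times\R^{16}=X\times\R^{18}$, with $\psi_0=g_0\times\psi^{\rm lin}$, and a continuation tree starting with $X\times\{0\}$ at $\lambda=0$, whose limit set contains at most $2\ell$ periodic orbits of each period.
\end{Prop}

\begin{proof}
1) Below level $\frac12$, split $X\times\{0\}$ into the basic sets and apply Lemmas~\ref{orient} and~\ref{standard}. We take $N=12d$, where $d$ bounds all the alphabets that occur. This gives a finite tree with $2\ell$ ends. At each end the map is $g_*\times\psi^\off$, and the set is $\{\xi_0\}\times|\Sigma|$.

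We continue each end separately. The factor $g_*$ and its hyperbolic fixed point $\xi_0$ stay fixed, so we omit them. Use Lemma~\ref{overwrite} to set $B\equiv1$, and apply Lemma~\ref{symbolic} to the subshift on track $M$.

2) Stage $n\ge1$ occupies the levels from $1-2^{-n}$ to $1-2^{-n-1}$. At its start, the \emph{main branch} has the switch off, has $\iota_n(\Sigma_n)$ on track $M$, and has zeros on the other data tracks. Write $c_n$ on track $C$ by Lemma~\ref{compute}, and split by Lemma~\ref{double}(1).

The main branch goes on with $\Sigma^+$, which is conjugate to $\Sigma_{n+1}$. Turn the switch off by Lemma~\ref{double}(2). By Lemma~\ref{compute}, write $\iota_{n+1}$ on track $M'$. The tracks $M$, $C$, $U$ are now sliding block codes of $M'$, so the same lemma erases them. For the next stage, exchange the names $M$ and $M'$.

The state $\Sigma^-$ consists of finitely many orbits of period $n$. If there are any, choose one of them, say $o_n$, and split $|\Sigma^-|$ into its single orbits. On each of these, track $C$ is a shift of $(2\,1^{n-1})^\infty$, so every $n$-periodic track is a sliding block code of $C$. On each orbit use Lemma~\ref{compute} twice. First write on $M'$ the $M$-track of $o_n$, aligned with $C$ as it is on $o_n$. Then erase $M$.

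All these branches have now reached the same map and the same orbit of period $n$, which we call $O_n$. They stay constant from then on.

The following property holds for the main branch during stage $n$, and at all later levels for the branches split off during stage $n$:
\begin{equation}\label{cert}
\begin{gathered}
\text{one of the tracks $M$, $M'$ is free and carries only}\\
\text{sequences from $\iota_n(\Sigma_n)$ or $\iota_{n+1}(\Sigma_{n+1})$.}
\end{gathered}
\end{equation}

3) We check that a single family suffices. Number the $J$ branches of the finite tree so that parents precede children. Write the path of maps on the $j$th branch as $\theta_j(\tau)$ composed with its initial map. Here $\theta_j(\tau)=\id$ for $\tau\le0$, and $\theta_j$ is constant for $\tau\ge1$. Consider the maps
\[
\theta_J(\tau_J)\circ\dots\circ\theta_1(\tau_1)\circ(g_0\times\psi^{\rm lin}),
\]
precomposed with the shears of Section~\ref{sec4}. They form a smooth family over $\R^J\times\mathcal V$ which contains all our maps. All branches run along the edges of one finite graph of line segments in this space.

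Embed this graph in $\R^3$, with the initial vertex at $0$. Choose a smooth map $\R^3\to\R^J\times\mathcal V$ which is constant near each vertex and maps each edge monotonically onto its segment. Pulling back gives the family over $\R^3$. After reparametrizing the continuations, we have a continuation tree in this family. Its sets are uniformly bounded by \eqref{lin}.

4) Let $(p,\lambda)\in\Omega$ satisfy $\psi_\lambda^k(p)=p$. Write it as a limit of points $(p_\nu,\lambda_\nu)$ of the tree with levels tending to $1$. We may assume that they all descend from the same end of the finite tree. Each $p_\nu$ lies on the main branch during some stage $n_\nu$, or on a branch split off during some stage $n_\nu$.

Suppose that $n_\nu\to\infty$. Pass to a subsequence for which the track in \eqref{cert} is always the same. We have $\psi_{\lambda_\nu}^i(p_\nu)\to\psi_\lambda^i(p)$ for $0\le i\le6k$, and the $y$-coordinates on that track are within $\frac15$ of the symbols. So for large $\nu$ the track carries a $k$-periodic word of length $6k+1$. This contradicts Lemma~\ref{symbolic}(3).

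Hence a subsequence of $(n_\nu)$ equals some constant $n$, and $(p,\lambda)$ lies on $O_n$. So each of the $2\ell$ ends contributes at most one periodic orbit of each period to $\Omega$.
\end{proof}

It remains to replace the Euclidean factor by a sphere.

\begin{Lem}\label{sphere}
Let $L'$ be a hyperbolic automorphism of $\R^{2m}$ which has a real logarithm, and whose stable and unstable subspaces have positive even dimensions. Let $G$ be compactly isotopic to $h\times L'$. Then $h\times\id$ on $X\times S^{2m}$ is isotopic to a diffeomorphism with at most twice as many periodic orbits of each period as $G$.
\end{Lem}

\begin{proof}
Write $L'=\exp A$. Identify the unstable and stable subspaces with complex vector spaces, with coordinates $v^u$ and $v^s$. We do this so that $H=|v^s|^2-|v^u|^2$ decreases strictly along the nonconstant trajectories of $A$.

View $S^{2m}$ as the unit sphere in $\mathbb C^m\times\R$, and use the projection to $\mathbb C^m$ as a chart at both poles. The function $H$ on the sphere is invariant under the circle action. Its critical set consists of the poles, where $H=0$, and two spheres in the equator.

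Choose a vector field which equals $A$ near the poles, vanishes on the critical set, and strictly decreases $H$ elsewhere. Compose its time-one map with a rotation whose angle is a circle-invariant function, equal to zero near the poles and to an irrational multiple of $\pi$ on the equator. The resulting diffeomorphism $\phi$ is isotopic to the identity. It satisfies $H\circ\phi<H$ off the critical set, and its only periodic points are the poles.

Let $U$ be a small closed ball around $0$ on which $\phi=L'$ in both charts. Let $U'\subset U$ be an open ball around $0$ with $L'(U')\subset U$. On $U\setminus U'$ we have $H-H\circ\phi\ge c_0>0$.

Conjugate $G$ by a homothety so that it agrees with $h\times L'$ outside $X\times U''$, where $U''$ is a very small ball. We arrange that $U''\cup L'(U'')\subset U'$ and that $|H|<c_0/2$ on this union. Replace $h\times\phi$ by $G$ near both poles, and call the result $f$. It is isotopic to $h\times\id$.

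Every periodic orbit of $f$ meets one of the two copies of $X\times U''$. Between consecutive visits, its sphere coordinate follows $\phi$ from $L'(U'')$ to $U''$. So $H$ drops by less than $c_0$ on this part of the orbit, which therefore cannot pass through $U\setminus U'$. Hence the orbit stays in one copy of $X\times U'$ and is a periodic orbit of $G$.
\end{proof}

Together with Theorem~\ref{coalesce} and Proposition~\ref{tree}, this yields our Wecken theorem for all periods.

\begin{Thm}\label{main}
Let $X$ be a closed simply connected manifold of positive dimension, let $h$ be a diffeomorphism of $X$, and let $m\ge12$. Then $h\times\id$ is isotopic to a $C^\infty$ diffeomorphism $f$ of $X\times S^{2m}$ which, for some constant $C$, has at most $C$ periodic orbits of each period. In particular,
\[
\#\Fix(f^n)\le C\sum_{k\mid n}k\le Cn(1+\log n)\qquad\text{for all }n\ge1 .
\]
\end{Thm}

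\begin{proof}
We may assume that $h$ is a Smale diffeomorphism, with $\ell$ basic sets. Take the family and the tree of Proposition~\ref{tree}, and multiply the family by $\frac12\id$ on $\R^{2m-24}$. Theorem~\ref{coalesce}, with $l=3$, gives a diffeomorphism $G$ of $X\times\R^{2m}$ with at most $2\ell$ periodic orbits of each period. It is compactly isotopic to $h\times L'$.

The matrix $L'$ is diagonalizable over $\mathbb C$, and its eigenvalues are positive or equal to $\pm i/10$. So it has a real logarithm. Its unstable subspace has dimension $8$, with one dimension from each track and one from the $(s,t)$-plane. Lemma~\ref{sphere} now gives $f$, with $C=4\ell$.
\end{proof}

\begin{Thm}\label{counter}
There is a $C^\infty$ diffeomorphism $f$ of $S^3\times S^3\times S^{24}$ such that $\#\Fix(f^n)=O(n\log n)$ and
\[
\lim_{n\to\infty}\frac1n\log|\cL(f^n)|=\log\frac{3+\sqrt5}2 .
\]
Thus the growth rate inequality \eqref{growth} is false for $C^\infty$ diffeomorphisms.
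\end{Thm}

\begin{proof}
Regard $S^3$ as the group of unit quaternions, and put $h(a,b)=(aba,ab)$. This is the composite of the diffeomorphisms $(a,b)\mapsto(a,ab)$ and $(a,b)\mapsto(ba,b)$. It preserves orientation and acts on $H_3(S^3\times S^3)$ by $D=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$.

The diffeomorphism $f$ of Theorem~\ref{main} therefore satisfies
\[
\cL(f^n)=\chi(S^{24})\,\cL(h^n)=2\,(2-\tr D^n).
\]
The largest eigenvalue of $D$ is $(3+\sqrt5)/2$.
\end{proof}

\begin{Rem}
The diffeomorphism of Theorem~\ref{counter} has at most $Cn$ periodic orbits of period at most $n$. By~\cite{BB}, this order of growth cannot be lowered. Simple connectivity cannot be dropped from Theorem~\ref{main}: if $h$ is a hyperbolic automorphism of a torus, then the Nielsen numbers of the iterates of $h\times\id$ grow exponentially.

The construction uses flat functions and many extra dimensions. It does not decide \eqref{growth} for real analytic maps or in low dimensions, and we do not know when the factor $S^{2m}$ can be omitted.
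\end{Rem}

\end{document}
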